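\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Fset}{\mathcal F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\med}{med}
\DeclareMathOperator{\LE}{LE}
\DeclareMathOperator{\proj}{proj}

\title{The Tripod Inequality for Random Spanning Trees, with a Proof that the Growth Exponent of Three-Dimensional Loop-Erased Walk Exceeds $3/2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The paths of a random spanning tree are loop-erased random walks. Their law is explicit, but good lower bounds on their length have required planarity or high dimension. We prove an inequality that holds on every finite network: the probability that $v$ is the branch point of $x,y,z$ is at most the product of the probabilities that $v$ lies on the paths from $x$ to $z$ and from $y$ to $z$. It follows from the real stability of a polynomial that counts the completions of rooted forests to spanning trees. On every vertex-transitive graph with $n$ vertices, the inequality shows that the loop-erased walk between two uniform vertices has at least $\sqrt n$ vertices on average. This proves a conjecture of Benjamini and Kozma. In three dimensions, we prove that the growth exponent of loop-erased walk satisfies $\beta>3/2$. The previous bounds were $1<\beta\le5/3$, and simulations give $\beta\approx1.624$.
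\end{abstract}

\section{Introduction}\label{sec:intro}

Random spanning trees and rooted forests provide random partitions of networks \cite{AG}, and they are among the basic critical models of statistical mechanics \cite{LP}. In both roles, the important quantities are nonlocal. One asks which vertices share a tree, and how long the path between two vertices is.

The law of the tree is well understood. It is sampled by the covering walk of Aldous and Broder \cite{Aldous,Broder} and by the loop-erased walks of Wilson \cite{Wilson96}. Zheng \cite{Zheng} recently derived it from a cofactor identity for rooted forests, and showed that a stopped covering walk tilts each forest by the weight of its completions to a tree. In this paper, we use completions to study the geometry of the tree.

We consider two questions about this geometry. On the complete graph with $n$ vertices, tree distances are of order $\sqrt n$. Can they be of smaller order on another vertex-transitive graph? Benjamini and Kozma \cite{BK} conjectured that they cannot. The second question concerns $\Z^3$, where loop-erased walk takes about $R^\beta$ steps to travel a distance $R$. How large is $\beta$? We prove the conjecture, and we show that $\beta>3/2$.

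To state the underlying result, let $T$ be the random spanning tree of a finite network. Write $[x,y]$ for the path from $x$ to $y$ in $T$, and $\med(x,y,z)$ for the unique vertex common to $[x,y]$, $[y,z]$ and $[z,x]$. We prove that
\begin{equation}\label{eq:tripod}
\pr\big(\med(x,y,z)=v\big)\le\pr\big(v\in[x,z]\big)\,\pr\big(v\in[y,z]\big)
\end{equation}
for all vertices $x,y,z,v$. We call \eqref{eq:tripod} the \emph{tripod inequality}. Its left side sums to one over $v$, so it gives lower bounds on the probability that a path visits a vertex.

Earlier work on the first question concerns graphs that behave like the complete graph. Aldous \cite{Aldous} treated expanders up to logarithmic factors. High-dimensional tori and more general rapidly mixing graphs were treated in \cite{BK,PR,MNS}, and the four-dimensional torus in \cite{Schw}. For the second question, the planar exponent is $5/4$ \cite{Kenyon}. In three dimensions, Kozma \cite{Kozma} constructed the scaling limit, Shiraishi \cite{Sh18} proved that $\beta$ exists, and Li and Shiraishi \cite{LS} obtained estimates up to constants. To our knowledge, the best bounds on its value have remained those of Lawler \cite{Lawler}, namely $1<\beta\le5/3$. Wilson's simulations give $\beta\approx1.624$ \cite{Wilson10}.

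The obstacle to \eqref{eq:tripod} appears when we condition on the path $[v,z]$. Let $h_x$ be the conditional probability that a walk from $x$ first hits this path at $v$. Wilson's algorithm bounds the left side of \eqref{eq:tripod} by $\E[h_xh_y]$, while the right side equals $\E[h_x]\E[h_y]$. A path that leaves $v$ exposed makes both $h_x$ and $h_y$ large, so this bound is not enough. The repulsion between the paths from $x$ and $y$ has to compensate for their common dependence on the third path.

We capture this compensation with a polynomial. Attach a variable to each pair of vertices, and sum over all rooted forests and all sets of pairs that complete them to a spanning tree. This \emph{completion polynomial} is real stable. One inequality between its coefficients is \eqref{eq:tripod}, which gives $\beta\ge3/2$. The inequality satisfied by its whole Hessian has a nonnegative deficit. We show that many spatial scales each contribute to this deficit, which rules out $\beta=3/2$.

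The algebraic tools are classical. Stability of the spanning tree polynomial is recorded in \cite{COSW}, and the differential operators that we apply to it are those of \cite{LiebSokal,MSS}. The way we sum \eqref{eq:tripod} is modeled on the tree-graph inequalities of Aizenman and Newman \cite{AN} for percolation.

There are four main results.
\begin{enumerate}
\item The completion polynomial is stable for arbitrary directed weights (Theorem~\ref{thm:stable}). Consequently, in a weight-proportional rooted forest, the probability that given vertices lie in distinct trees is log-submodular (Theorem~\ref{thm:separate}).
\item The tripod inequality holds on every finite network (Theorem~\ref{thm:tripod}).
\item The Benjamini-Kozma conjecture holds with constant one (Theorem~\ref{thm:transitive}).
\item In three dimensions, $\beta\ge3/2$ (Theorem~\ref{thm:weak}), and in fact $\beta>3/2$ (Theorem~\ref{thm:strict}). Only the strict inequality needs the sharp estimates of \cite{LS,ACHS}.
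\end{enumerate}

Section~\ref{sec:prelim} collects definitions and the known results that we use. Section~\ref{sec:walk} relates the length of the walk to the location of the branch point. Sections~\ref{sec:inequality} and~\ref{sec:proof} state and prove the tripod inequality, and Section~\ref{sec:consequences} applies it. Section~\ref{sec:numerics} compares the bounds with exact values. Two auxiliary lemmas are proved in Appendix~\ref{sec:appendix}.

\section{Preliminaries}\label{sec:prelim}

The argument has an algebraic part on finite graphs and a probabilistic part on $\Z^3$. We introduce the objects for each in turn.

\subsection{Notation and stable polynomials}

For variables $(z_i)$ and a set $S$ of indices, we write $z^S:=\prod_{i\in S}z_i$. The indicator of a statement $E$ is $1(E)$. The letters $c,C$ denote positive absolute constants whose values may change from line to line.

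A polynomial with real coefficients is \emph{stable} if it is identically zero, or if it does not vanish when all its variables have positive imaginary part. The following facts are standard \cite{COSW,BBL,Wagner}. We recall their justification in Appendix~\ref{sec:appendix}.

\begin{lemma}[Stable polynomials]\label{lem:stable}
\begin{itemize}
\item[(a)] Stability is preserved by substituting nonnegative linear combinations of variables, by giving a variable a real value, and by applying $\zeta+\partial/\partial s$ for a real number $\zeta$ and a variable $s$.
\item[(b)] The polynomial $\sum_Tx^T$, summed over the spanning trees of a complete graph, is stable.
\item[(c)] If $a_0+a_1s+a_2t+a_3st$ is stable, then $a_0a_3\le a_1a_2$.
\item[(d)] If $p$ is stable with nonnegative coefficients and $p(0)=1$, then $\nabla p(0)\nabla p(0)^{\top}-\nabla^2p(0)$ is positive semidefinite.
\end{itemize}
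\end{lemma}

\subsection{Forests, completions, and tripods}

Let $V$ be a finite set with weights $w_{uv}\ge0$ on ordered pairs of distinct vertices.

\begin{definition}[Forests and completions]\label{def:forest}
Let $B\subseteq V$ be nonempty.
\begin{itemize}
\item[(a)] $\Fset_B$ is the set of spanning forests on $V$ in which each tree contains exactly one vertex of $B$, called its root. For $u\notin B$, let $f(u)$ be the neighbor of $u$ on the path to its root. The \emph{weight} of $F\in\Fset_B$ is $w(F):=\prod_{u\notin B}w_{uf(u)}$.
\item[(b)] A \emph{completion} of $F$ is a set $I$ of unordered pairs, disjoint from $F$, such that $F\cup I$ is a spanning tree on $V$. With one variable $y_{uv}$ for each unordered pair, we put $\varphi_F(y):=\sum_Iy^I$, the sum being over the completions of $F$.
\end{itemize}
\end{definition}

The completions in \cite{Zheng} are directed, and each added edge enters a root. Here an added edge may join any two vertices in different trees.

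A \emph{network} is a connected graph with symmetric positive edge weights. Its random spanning tree $T$ has law proportional to the product of the edge weights. The \emph{median} of $x,y,z$ is $\med(x,y,z)$, and the three paths from the median to $x,y,z$ are the \emph{arms}. By \cite{Pemantle,Wilson96}, the path $[x,z]$ is distributed as the loop erasure of the network walk from $x$ stopped at $z$. Given this path, the arm to $y$ is the loop erasure of an independent walk from $y$ stopped on hitting the path. The hitting point is the median.

\subsection{The infinite loop-erased walk}\label{sec:infinite}

On $\Z^3$, let $|\cdot|$ be the supremum norm, $\Lambda(a,r):=\{v:|v-a|\le r\}$, and $\Lambda_r:=\Lambda(0,r)$. Let $\gamma_x$ be the loop erasure of a simple random walk started at $x$ and run forever. We write $\xi_R$ for the number of vertices of $\gamma_0$ before it first leaves $\Lambda_R$, and
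\[
\tau(v):=\pr(v\in\gamma_0),\qquad N(R):=\sum_{v\in\Lambda_R}\tau(v).
\]
Let $\med(x,y,\infty)$ be the first vertex of $\gamma_x$ hit by an independent walk from $y$. The arms are the two parts into which this vertex divides $\gamma_x$, and the loop erasure of the stopped second walk. They can be realized as paths of the uniform spanning tree $\mathcal U$ of $\Z^3$ \cite{Pemantle,BLPS}.

Let $G_n$ be the network obtained by identifying all vertices outside $\Lambda_n$ to one vertex $\partial$. We write $\pr_n$ for its tree law and $\tau_n(x,v):=\pr_n(v\in[x,\partial])$. We may use the same walks in $G_n$ and in $\Z^3$. By transience, the path $[x,\partial]$ then agrees with $\gamma_x$ in any fixed box for all large $n$, almost surely. Hence $\tau_n(x,v)\to\tau(v-x)$. For the same reason, the median and the parts of the arms in any fixed box eventually agree with their infinite counterparts.

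We use the following published results.

\begin{theorem}[Known estimates]\label{thm:known}
There is a number $\beta\in(1,5/3]$, the \emph{growth exponent}, for which (a) and (b) hold.
\begin{itemize}
\item[(a)] $cR^\beta\le\E\xi_R\le CR^\beta$ for all $R\ge1$ \cite{Lawler,Sh18,LS}.
\item[(b)] With $d_{\mathcal U}$ the graph distance in $\mathcal U$ \cite{ACHS},
\[
\lim_{\delta\downarrow0}\limsup_{R\to\infty}\pr\big(\text{some }u,v\in\Lambda_R\text{ have }|u-v|\ge R/4\text{ and }d_{\mathcal U}(u,v)\le\delta R^\beta\big)=0 .
\]
\item[(c)] If increasing events $E_1,\dots,E_k$ for $\mathcal U$ depend on disjoint finite sets of edges, then $\pr(\bigcap_iE_i)\le\prod_i\pr(E_i)$ \cite{FM,LP}.
\end{itemize}
\end{theorem}

Part (b) combines two facts established in \cite{ACHS} for the scaling limit of $\mathcal U$. The rescaled embedding of the tree is equicontinuous on intrinsic balls, and with high probability a Euclidean ball of radius $R$ lies in an intrinsic ball of radius a large multiple of $R^\beta$. For standard estimates on simple random walk, including the Harnack inequality, we refer to \cite{LL}.

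\section{The loop-erased walk and the sum over medians}\label{sec:walk}

On a finite graph, every triple has exactly one median. On $\Z^3$, we need a local version of this statement. Its proof uses the symmetry argument of Lyons, Peres and Schramm \cite{LPS}.

\begin{proposition}[Location of the median]\label{prop:median}
There are an integer $K\ge1$ and $c>0$ such that, for all integers $L\ge1$ and all $x,y\in\Lambda_L$,
\[
\pr\big(\med(x,y,\infty)\in\Lambda_{KL}\big)\ge c .
\]
\end{proposition}

\begin{proof}
Let $X,Y$ be the walks from $x,y$, put $t:=12L^2$, and let $I$ count the pairs $0\le i,j\le t$ with $X_i=Y_j$. Write $p_k$ for the transition probabilities and $G:=\sum_{k\le t}p_k$. The Gaussian bounds give
\[
\E I=\sum_{i,j\le t}p_{i+j}(x,y)\ge cL,\qquad
b:=\sum_vG(0,v)^2\le\sum_{k\le2t}(k+1)p_k(0,0)\le CL .
\]
By the Markov property and the Cauchy-Schwarz inequality,
\[
\E I^2\le\sum_{u,v}\big(G(x,u)+G(x,v)\big)\big(G(y,u)+G(y,v)\big)G(u,v)^2\le4b^2 .
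\]

For a pair counted by $I$, let $\eta:=\LE(X[0,i])$ be the loop erasure at time $i$. Let $k_X$ and $k_Y$ be the smallest indices of vertices of $\eta$ visited by $X[i,\infty)$ and by $Y[j,\infty)$. Let $I'$ count the pairs for which also $k_Y\le k_X$. Given $X[0,i]$ and $Y[0,j]$, the two futures are independent and identically distributed. Thus $\E I'\ge\E I/2$, and
\[
\pr(I'>0)\ge\frac{(\E I)^2}{4\,\E I^2}\ge c_0>0 .
\]
The segment $\eta[0,k_X]$ is never erased. Hence, if $I'>0$, the walk $Y$ visits $\gamma_x\cap X[0,t]$.

Choose $K_1$ so that $X[0,t]$ leaves $\Lambda_{K_1L}$ with probability at most $c_0/4$. Then choose $K$ so that $Y$ returns to $\Lambda_{K_1L}$ after leaving $\Lambda_{KL}$ with probability at most $c_0/4$. Both choices are uniform in $L,x,y$. With probability at least $c_0/2$, the walk $Y$ hits $\gamma_x$ before it leaves $\Lambda_{KL}$.
\end{proof}

We keep this $K$ from now on. The quantity $N(L)$ includes visits made after the path has left $\Lambda_L$ and come back. The next lemma, proved in Appendix~\ref{sec:appendix}, shows that they cost only a constant factor.

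\begin{lemma}[Visits and exit times]\label{lem:exit}
If $L$ is a power of two, then $N(L)\le C\,\E\xi_{2L}$.
\end{lemma}

By Proposition~\ref{prop:median}, an average vertex of $\Lambda_{KL}$ is the median with probability at least $cL^{-3}$. Once \eqref{eq:tripod} is available, such a vertex must lie on a path with probability at least of order $L^{-3/2}$.

\section{The tripod inequality}\label{sec:inequality}

We obtain \eqref{eq:tripod} from a statement about forests with any number of roots. This statement needs no symmetry of the weights.

\begin{definition}[Completion polynomial]\label{def:poly}
Given weights $w_{uv}\ge0$ and root weights $\zeta_u\ge0$, the \emph{completion polynomial} is
\[
\Psi(y):=\sum_{\emptyset\ne B\subseteq V}\zeta^B\sum_{F\in\Fset_B}w(F)\,\varphi_F(y).
\]
\end{definition}

\begin{theorem}[Stability]\label{thm:stable}
The completion polynomial is stable.
\end{theorem}

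The first consequence concerns the partition of the vertices into trees.

\begin{theorem}[Separation probabilities]\label{thm:separate}
Fix a root set $B$ for which some forest has positive weight, and sample $F\in\Fset_B$ with probability proportional to $w(F)$. For $S\subseteq V\setminus B$, let $q(S)$ be the probability that the vertices of $S$ lie in pairwise distinct trees. Then $\sum_Sq(S)z^S$ is stable. In particular, for distinct $x,y\notin S\cup B$,
\begin{equation}\label{eq:submod}
q(S\cup\{x,y\})\,q(S)\le q(S\cup\{x\})\,q(S\cup\{y\}).
\end{equation}
\end{theorem}

\begin{theorem}[Tripod inequality]\label{thm:tripod}
Inequality \eqref{eq:tripod} holds for all vertices $x,y,z,v$ of every finite network.
\end{theorem}

\begin{remark}[The role of reversibility]
Theorem~\ref{thm:separate} applies to the weight-proportional forests of every Markov chain, including the nonreversible ones considered in \cite{Zheng}. Symmetry enters only in Theorem~\ref{thm:tripod}, where we move the root of the tree to $v$ without changing its law.
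\end{remark}

\section{Proof of the tripod inequality}\label{sec:proof}

A rooted forest is an acyclic set of edges in which each nonroot vertex owns exactly one incident edge. The spanning tree polynomial enforces acyclicity, and differentiation will enforce ownership.

\subsection{Stability of the completion polynomial}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Introduce a variable $s_u$ for each vertex, and put
\[
P(y,s):=\sum_T\ \prod_{\{u,v\}\in T}\big(y_{uv}+w_{uv}s_u+w_{vu}s_v\big),
\]
where $T$ runs over the spanning trees of the complete graph on $V$. By Lemma~\ref{lem:stable}(a) and (b), the polynomial $P$ is stable.

In the expansion of the product, each edge $\{u,v\}$ of $T$ is either free, with factor $y_{uv}$, or owned by an endpoint, say $u$, with factor $w_{uv}s_u$. Consider a term whose monomial in $s$ is $s^{V\setminus B}$. Each vertex outside $B$ owns one edge, and no vertex of $B$ owns any. The owned edges form a spanning forest $F$. A tree of $F$ with $k$ vertices has $k-1$ edges, so it contains exactly one vertex of $B$. Following owned edges never repeats an edge, so it leads to this vertex. Thus $F\in\Fset_B$, each $u\notin B$ owns $\{u,f(u)\}$, and the free edges form a completion of $F$.

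Conversely, each $F\in\Fset_B$ and each completion of $F$ give exactly one such term. The coefficient of $s^{V\setminus B}$ is therefore $\sum_{F\in\Fset_B}w(F)\varphi_F(y)$, and it is zero for $B=\emptyset$. It follows that
\[
\Psi(y)=\prod_{u\in V}\Big(\zeta_u+\frac{\partial}{\partial s_u}\Big)P(y,s)\,\Big|_{s=0},
\]
which is stable by Lemma~\ref{lem:stable}(a).
\end{proof}

\subsection{Proofs of the two inequalities}

\begin{proof}[Proof of Theorem~\ref{thm:separate}]
Add a vertex $*$ with all weights to and from it equal to zero. Set $w_{uv}=0$ for $u\in B$, which does not affect the law of $F$, and let $\zeta$ be the indicator of $B\cup\{*\}$. Only the root set $B\cup\{*\}$ then contributes to $\Psi$, and $*$ is isolated in every forest of positive weight.

Set $y_{*u}=1$ for $u\in B$, set $y_{*u}=z_u$ for $u\in V\setminus B$, and set all other variables to zero. A contributing completion joins $*$ to one vertex in each other tree. After division by the total weight of $\Fset_B$, the polynomial becomes
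\[
\E\prod_{r\in B}\Big(1+\sum_{u\ne r\text{ in the tree of }r}z_u\Big)=\sum_Sq(S)z^S,
\]
which is therefore stable. Differentiate once in each variable indexed by $S$, and set all variables except $z_x,z_y$ to zero. Lemma~\ref{lem:stable}(c) gives \eqref{eq:submod}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tripod}]
Suppose first that $x,y,z,v$ are distinct. Split $v$ into one new vertex for each edge at $v$, and take the new vertices as the roots. This is a weight-preserving bijection between the spanning trees of the network and the rooted forests of the split graph. Under it, $q(S)$ is the probability that the vertices of $S$ lie in distinct components of $T-v$. Hence
\[
q(\{z\})=1,\qquad q(\{x,z\})=\pr(v\in[x,z]),\qquad q(\{x,y,z\})=\pr(\med(x,y,z)=v),
\]
and \eqref{eq:submod} with $S=\{z\}$ is \eqref{eq:tripod}.

If $v=z$, the right side of \eqref{eq:tripod} is one. If $v=x$, both sides equal $\pr(x\in[y,z])$, and the case $v=y$ is symmetric. Finally, if $v\notin\{x,y,z\}$ and two of $x,y,z$ coincide, the left side is zero.
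\end{proof}

Applying the theorem in $G_n$ with $z=\partial$ and letting $n\to\infty$, we obtain on $\Z^3$
\begin{equation}\label{eq:tripodZ}
\pr\big(\med(x,y,\infty)=v\big)\le\tau(v-x)\,\tau(v-y).
\end{equation}

\section{Consequences for the loop-erased walk}\label{sec:consequences}

We first sum the tripod inequality on transitive graphs and on $\Z^3$. We then return to the completion polynomial to show that the resulting exponent $3/2$ is not attained.

\subsection{The Benjamini-Kozma conjecture}

A network is \emph{transitive} if its weight-preserving automorphisms act transitively on its vertices.

\begin{theorem}[Transitive networks]\label{thm:transitive}
Consider a transitive network with $n$ vertices. Let $\ell$ be the expected number of vertices of the loop-erased walk between two independent uniform vertices. Then $\ell\ge\sqrt n$.
\end{theorem}

\begin{proof}
Join a new vertex $\partial$ to every vertex of $V$ by an edge of weight $\varepsilon$. In the new network, put $\tau_\varepsilon(x,v):=\pr(v\in[x,\partial])$ for $x,v\in V$. By transitivity, all row sums of this square matrix are equal, and so are all column sums. They therefore have a common value $\ell_\varepsilon$. Theorem~\ref{thm:tripod} gives
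\begin{equation}\label{eq:chi}
\sum_{y\in V}\pr\big(\med(x,y,\partial)\ne\partial\big)\le\sum_{v\in V}\tau_\varepsilon(x,v)\sum_{y\in V}\tau_\varepsilon(y,v)=\ell_\varepsilon^2 .
\end{equation}
As $\varepsilon\downarrow0$, the tree converges in law to the random spanning tree of the original network, with $\partial$ attached as a leaf to an independent uniform vertex. The left side of \eqref{eq:chi} then tends to $n$, and $\ell_\varepsilon$ tends to $\ell$.
\end{proof}

\begin{remark}[Random rooted forests]
For fixed $\varepsilon$, deleting $\partial$ leaves the random rooted forest studied in \cite{AG}. On a transitive network, \eqref{eq:chi} says that the mean size of the tree containing $x$ is at most the square of the mean number of vertices on the path from $x$ to its root.
\end{remark}

\subsection{The growth exponent in three dimensions}

\begin{theorem}[Length in three dimensions]\label{thm:weak}
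For all $R\ge1$, we have $\E\xi_R\ge cR^{3/2}$. In particular, $\beta\ge3/2$.
\end{theorem}

\begin{proof}
Sum \eqref{eq:tripodZ} over $x,y\in\Lambda_L$ and $v\in\Lambda_{KL}$. By Proposition~\ref{prop:median},
\[
cL^6\le\sum_{v\in\Lambda_{KL}}\Big(\sum_{x\in\Lambda_L}\tau(v-x)\Big)^2\le CL^3\,N\big((K+1)L\big)^2 .
\]
Since $N$ is nondecreasing and at least one, $N(R)\ge cR^{3/2}$ for all $R\ge1$. Lemma~\ref{lem:exit} and the monotonicity of $\xi_R$ give the claim.
\end{proof}

\subsection{The strict inequality}

\begin{theorem}[Growth exponent]\label{thm:strict}
The growth exponent of loop-erased random walk on $\Z^3$ satisfies $\beta>3/2$.
\end{theorem}

For the proof, we assume that $\beta=3/2$ and derive a contradiction. The three lemmas below are stated under this assumption. By Theorem~\ref{thm:known}(a) and Lemma~\ref{lem:exit}, it implies
\begin{equation}\label{eq:Nupper}
N(r)\le Cr^{3/2}\qquad(r\ge1).
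\end{equation}

The first lemma finds many scales at which all three arms are long. For $\delta>0$, let $E_{xy}(\rho)$ be the event that the median $m$ of $x,y,\infty$ lies in $\Lambda_{KL}$ and each arm has at least $\delta\rho^{3/2}$ edges inside $\Lambda(m,\rho)$. Sums over $\{x,y\}$ run over the two-element subsets of $\Lambda_L$.

\begin{lemma}[Good scales]\label{lem:good}
There are $\delta,c>0$ such that, for all large $L$, at least $c\log L$ powers of two $\rho\le\sqrt L$ satisfy
\begin{equation}\label{eq:good}
\sum_{\{x,y\}}\pr\big(E_{xy}(\rho)\big)\ge cL^6 .
\end{equation}
\end{lemma}

\begin{proof}
Put $J:=\lfloor\frac14\log_2L\rfloor$, and consider the scales $\rho=2^j$ with $J<j\le2J$. Call $\rho$ \emph{short at $v$} if $\mathcal U$ contains a path with fewer than $\delta\rho^{3/2}$ edges that lies in the shell $\Lambda(v,\rho)\setminus\Lambda(v,\rho/2)$ and joins its innermost and outermost layers. By Theorem~\ref{thm:known}(b), we can fix $\delta$ so that this event has probability at most $2^{-34}$ for all large $\rho$.

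For fixed $v$, these events are increasing and depend on disjoint sets of edges. By Theorem~\ref{thm:known}(c), at least $J/2$ scales are short at $v$ with probability at most $2^J2^{-17J}\le CL^{-4}$. Thus, with probability $1-O(1/L)$, fewer than $J/2$ scales are short at each $v\in\Lambda_{KL}$.

By \eqref{eq:tripodZ} and \eqref{eq:Nupper}, the expected number of pairs whose median lies in $\Lambda_{KL}$ and within distance $\sqrt L$ of $x$ or $y$ is at most
\[
|\Lambda_{KL}|\,N(\sqrt L)\,N\big((K+1)L\big)=O(L^{21/4}).
\]
For every other pair with median in $\Lambda_{KL}$, each arm crosses each of the $J$ shells around the median. Then $E_{xy}(\rho)$ holds unless $\rho$ is short at the median. Proposition~\ref{prop:median} now shows that the left side of \eqref{eq:good}, summed over the $J$ scales, is at least $cJL^6$. Each scale contributes at most $CL^6$, so a fixed proportion of the scales satisfy \eqref{eq:good}.
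\end{proof}

We call these scales \emph{good}. Given a large $L$, we fix $n>6KL$ so large that the following hold in $G_n$. First, \eqref{eq:good} holds at every good scale with $\pr_n$, $\partial$ and $c/2$ in place of $\pr$, $\infty$ and $c$. Second,
\begin{equation}\label{eq:taun}
\tau_n(x,v)\le2\tau(v-x)\qquad(x,v\in\Lambda_{5KL}).
\end{equation}
Such an $n$ exists by Section~\ref{sec:infinite}, since $\tau$ is positive.

Consider the completion polynomial of $G_n$, with the weights out of $\partial$ set to zero and with $\zeta$ the indicator of $\Lambda_L\cup\{\partial\}$. Then $Z:=\Psi(0)$ is the total weight of the spanning trees. Let $\lambda$ and $M$ be the gradient and the Hessian of $\Psi/Z$ at zero, viewed as a linear and a bilinear form. Write $g_{ab}$ for the coordinate vector of the variable $y_{ab}$, and $g_{aa}:=0$. By Definition~\ref{def:poly},
\begin{align*}
\lambda(g_{ab})&=\frac1Z\sum_{x\in\Lambda_L}\ \sum_{F\in\Fset_{\{x,\partial\}}}w(F)\,1(a,b\text{ lie in different trees}),\\
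M(g_{ab},g_{uv})&=\frac1Z\sum_{\{x,y\}}\ \sum_{F\in\Fset_{\{x,y,\partial\}}}w(F)\,1(\text{the pairs }ab,uv\text{ complete }F).
\end{align*}
By Theorem~\ref{thm:stable} and Lemma~\ref{lem:stable}(d), the form $\lambda(A)^2-M(A,A)$ is positive semidefinite. Hence $\|A\|^2:=2\lambda(A)^2-M(A,A)$ defines a seminorm that comes from a positive semidefinite inner product. The form $M$ is the difference of two positive semidefinite forms whose sum is $\|\cdot\|^2$, and $M(g_{ab},g_{ab})=0$. Therefore
\begin{equation}\label{eq:norm}
|M(A,A')|\le\|A\|\,\|A'\|,\qquad|\lambda(A)|\le\|A\|,\qquad\|g_{ab}\|=\sqrt2\,\lambda(g_{ab}).
\end{equation}

Let $\Delta h(a):=\sum_{a'\sim a}(h(a')-h(a))$ be the lattice Laplacian. Our test vectors are
\[
D_{ab}:=\sum_{a'\sim a}(g_{a'b}-g_{ab}).
\]
The next lemma evaluates both forms on these vectors in terms of the spanning tree. For a pair $\{x,y\}$, let $A_1,A_2,A_3$ be the arms of $x,y,\partial$. Let $\proj_i(b)$ be the vertex nearest to $b$ in $T$ on the path formed by the two arms other than $A_i$.

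\begin{lemma}[Adding one edge]\label{lem:switch}
Let $a,b,u\in\Lambda_{5KL}$, and let $e$ be a lattice edge at $u$. Then
\begin{align}
\lambda(D_{ab})&=2\sum_{x\in\Lambda_L}\pr_n\big(\med(x,b,\partial)=a\big)-1(a\in\Lambda_L),\label{eq:switch1}\\
M(g_e,D_{ab})+\lambda(g_e)&\ge2\sum_{\{x,y\}}\sum_{i=1}^3\pr_n\big(e\in A_i,\ \proj_i(b)=a\big).\label{eq:switch2}
\end{align}
\end{lemma}

\begin{proof}
We begin with a count in a fixed tree $T$. Let $\pi$ be a path of $T$ with distinct endpoints, and let $m$ be its vertex nearest to $b$. Give an edge of $\pi$ at $a$ the sign $+1$ if $a$ and $b$ lie on the same side of that edge in $T$, and $-1$ otherwise. If $\pi$ is oriented away from $m$, the sum of these signs is the outdegree of $a$ minus its indegree. It therefore equals
\begin{equation}\label{eq:signs}
2\cdot1(a=m)-1(a\text{ is an endpoint of }\pi).
\end{equation}

In $\lambda(D_{ab})$, a forest $F\in\Fset_{\{x,\partial\}}$ and a neighbor $a'$ contribute only if $a$ and $a'$ lie in different trees. Adding the edge $aa'$, which has weight one, is a weight-preserving bijection from these pairs $(F,a')$ to spanning trees with a marked edge of $[x,\partial]$ at $a$. The contribution has the sign defined above. Applying \eqref{eq:signs} to $\pi=[x,\partial]$ gives \eqref{eq:switch1}. Adding $e$ instead gives
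\begin{equation}\label{eq:lambdae}
\lambda(g_e)=\sum_{x\in\Lambda_L}\pr_n(e\in[x,\partial]).
\end{equation}

Now let $F\in\Fset_{\{x,y,\partial\}}$. The pairs $e$ and $ab$ complete $F$ exactly when $e$ joins two of its trees and the third tree contains exactly one of $a,b$. Thus $(F,a')$ contributes to $M(g_e,D_{ab})$ exactly when $e$ and $aa'$ complete $F$. Adding both edges is a weight-preserving bijection onto the spanning trees in which $e$ lies on an arm and an edge at $a$ is marked on another arm. The third tree of $F$ is one side of the marked edge, so the contribution again has the sign defined above.

When $e\in A_i$, we apply \eqref{eq:signs} to the path formed by the other two arms. The positive terms give the right side of \eqref{eq:switch2}. A negative term requires the pair to be $\{a,y\}$ for some $y$, with $e$ on the arm to $y$ or on the arm to $\partial$. In that case $e\in[y,\partial]$. By \eqref{eq:lambdae}, the negative terms total at most $\lambda(g_e)$ in absolute value.
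\end{proof}

The first identity, together with the tripod inequality, bounds the seminorm.

\begin{lemma}[Size of a pair]\label{lem:pair}
If $a,b\in\Lambda_{4KL}$ and $|a-b|\le L/2$, then $\|g_{ab}\|\le CL^{3/2}|a-b|^{1/2}$.
\end{lemma}

\begin{proof}
Let $r:=|a-b|\ge1$ and $h(v):=\lambda(g_{vb})$, so that $h\ge0$ and $h(b)=0$. For $v\in\Lambda(b,2r)$, we combine \eqref{eq:switch1}, Theorem~\ref{thm:tripod}, \eqref{eq:taun} and \eqref{eq:Nupper} to get
\[
-1\le\Delta h(v)\le2\tau_n(b,v)\sum_{x\in\Lambda_L}\tau_n(x,v)\le CL^{3/2}\tau(v-b).
\]
Let $\sigma$ be the exit time of a simple random walk $X$ from $\Lambda(b,2r)$. The Green function is at most $C/(1+|v-b|)$. Dynkin's formula and \eqref{eq:Nupper}, applied on dyadic shells, give
\[
\E_bh(X_\sigma)\le CL^{3/2}\sum_{v\in\Lambda_{2r}}\frac{\tau(v)}{1+|v|}\le CL^{3/2}r^{1/2}.
\]
By Dynkin's formula at $a$ and the Harnack inequality,
\[
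h(a)\le\E_ah(X_\sigma)+\E_a\sigma\le C\,\E_bh(X_\sigma)+Cr^2\le CL^{3/2}r^{1/2}.
\]
The claim follows from \eqref{eq:norm}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:strict}]
By Theorem~\ref{thm:weak}, it suffices to contradict $\beta=3/2$.

\emph{Step 1: an upper bound on the sum over scales.} Let $\phi_r$ be the convolution of the uniform distribution on $\Lambda_r$ with itself. It is symmetric and supported in $\Lambda_{2r}$. Its first and second differences have $\ell^1$ norms at most $C/r$ and $C/r^2$, and $\phi_r*\phi_r\ge cr^{-3}$ on $\Lambda_r$.

Let $H\ge2$ be a power of two, to be chosen in Step~2 independently of $L$. We take $L$ so large that $H\sqrt L\le L/100$. Put
\[
S(u):=1(u\in\Lambda_{3KL})\sum_{u'\sim u}g_{uu'},\qquad U_\rho:=(\phi_\rho-\phi_{H\rho})*S .
\]
By Lemma~\ref{lem:pair}, $\|S(u)\|\le CL^{3/2}$. For $\theta\in[-\pi,\pi]^3$, we have $|1-\hat\phi_r(\theta)|\le Cr|\theta|$ and $|\hat\phi_r(\theta)|\le C/(r|\theta|)$. Hence the sum of $|\hat\phi_\rho(\theta)-\hat\phi_{H\rho}(\theta)|^2$ over all powers of two $\rho$ is at most a constant $C_H$ depending only on $H$. Plancherel's identity for vector-valued functions gives
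\begin{equation}\label{eq:total}
\sum_\rho\sum_{v\in\Z^3}\|U_\rho(v)\|^2\le C_H\sum_u\|S(u)\|^2\le C\,C_HL^6 .
\end{equation}

\emph{Step 2: two averages at a good scale.} Fix a good scale $\rho$ and put $R:=H\rho$. For $u\in\Lambda_{3KL}$ and $a\in\Lambda_{4KL}$, define
\[
W(a):=\sum_b\phi_R(b-a)D_{ab},\qquad
\Theta(u,a):=M\big(S(u),W(a)\big)+\lambda\big(S(u)\big).
\]
By \eqref{eq:switch2}, $\Theta\ge0$. We compare the averages
\[
J_r:=\sum_{v\in\Lambda_{2KL}}\sum_{u,a}\phi_r(u-v)\,\phi_\rho(a-v)\,\Theta(u,a)\qquad(r=\rho,R).
\]

Every vertex $b$ attaches to the union of the arms at a point of some arm $A_i$. For that $i$, the vertex $\proj_i(b)$ is the median. Hence \eqref{eq:switch2} gives, for $a\in\Lambda_{KL}$,
\[
\sum_{u\in\Lambda(a,\rho)}\Theta(u,a)\ge2\delta\rho^{3/2}\sum_{\{x,y\}}\pr_n\big(E_{xy}(\rho),\ \med(x,y,\partial)=a\big).
\]
We sum over $a\in\Lambda_{KL}$, and use \eqref{eq:good} and the lower bound on $\phi_\rho*\phi_\rho$. This yields
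\begin{equation}\label{eq:Jlow}
J_\rho\ge c_1L^6\rho^{-3/2}.
\end{equation}

Next, let $\psi$ be either $\phi_\rho$ or $\phi_R*\phi_\rho$. Summation by parts in $a$ gives
\[
(\psi*W)(u)=\sum_{a,b}\Delta_a\big[\psi(a-u)\phi_R(b-a)\big]\,g_{ab}.
\]
By the product rule for differences, the coefficients have $\ell^1$ norm at most $C\rho^{-2}$ in the first case and $CR^{-2}$ in the second. They vanish unless $|a-b|\le2R+1$. For $u\in\Lambda_{3KL}$, Lemma~\ref{lem:pair} therefore gives
\begin{equation}\label{eq:Wnorm}
\|(\phi_\rho*W)(u)\|\le CH^{1/2}L^{3/2}\rho^{-3/2},\qquad
\|(\phi_R*\phi_\rho*W)(u)\|\le CL^{3/2}R^{-3/2}.
\end{equation}
All terms of $J_R$ have $u\in\Lambda_{3KL}$. Since $\Theta\ge0$, we may keep this restriction and let $v$ run over $\Z^3$. By \eqref{eq:norm}, \eqref{eq:Wnorm} and $R\le L$,
\begin{equation}\label{eq:Jup}
J_R\le\sum_{u\in\Lambda_{3KL}}\Big(M\big(S(u),(\phi_R*\phi_\rho*W)(u)\big)+\lambda\big(S(u)\big)\Big)\le C_2L^6R^{-3/2}.
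\end{equation}
The constants $c_1$ and $C_2$ do not depend on $H$. We now fix $H$ so that $C_2H^{-3/2}\le c_1/2$.

\emph{Step 3: the contribution of a good scale.} By \eqref{eq:Jlow}, \eqref{eq:Jup}, \eqref{eq:norm}, \eqref{eq:Wnorm} and the Cauchy-Schwarz inequality,
\begin{align*}
\frac{c_1}2L^6\rho^{-3/2}\le J_\rho-J_R
&=\sum_{v\in\Lambda_{2KL}}\Big(M\big(U_\rho(v),(\phi_\rho*W)(v)\big)+\lambda\big(U_\rho(v)\big)\Big)\\
&\le CH^{1/2}L^3\rho^{-3/2}\Big(\sum_v\|U_\rho(v)\|^2\Big)^{1/2}.
\end{align*}
Thus each good scale contributes at least $cL^6/H$ to the left side of \eqref{eq:total}. The number of good scales is then bounded independently of $L$, which contradicts Lemma~\ref{lem:good}.
\end{proof}

\begin{remark}[Dimensions]
The scaling limit of three-dimensional loop-erased walk has Hausdorff dimension $\beta$ \cite{Sh19}. The tree $\mathcal U$ has volume growth exponent $3/\beta$ and spectral dimension $6/(3+\beta)$ \cite{ACHS}. By Theorem~\ref{thm:strict}, the first number exceeds $3/2$, and the other two are strictly below their mean-field values $2$ and $4/3$.
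\end{remark}

\section{Numerical illustration}\label{sec:numerics}

Two exactly solvable examples show how much the inequalities lose. First, join $v$ to $x,y,z$ by edges of weight one, and join $x,y,z$ to each other by edges of weight $t$. Enumerating the sixteen spanning trees gives
\[
\pr\big(\med(x,y,z)=v\big)=\frac1{(1+3t)^2},\qquad
\pr\big(v\in[x,z]\big)=\frac{1+4t}{(1+3t)^2}.
\]
The ratio of the two sides of \eqref{eq:tripod} is $(1+3t)^2/(1+4t)^2$. It equals $0.64$ at $t=1$ and tends to one as $t\downarrow0$. The constant in the tripod inequality is therefore optimal.

Second, on the complete graph,
\[
\ell=\sum_{k=1}^n\prod_{j=1}^{k-1}\Big(1-\frac jn\Big)\sim\sqrt{\pi n/2}\approx1.253\sqrt n .
\]
Hence Theorem~\ref{thm:transitive} has the optimal order, and its constant is within a factor $1.26$ of the best possible one.

\section{Discussion}\label{sec:discussion}

The completion polynomial turns the repulsion between tree paths into inequalities between coefficients. Because every triple has exactly one median, these inequalities force loop-erased paths to be long. Three problems remain.

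First, our proof gives no explicit lower bound on $\beta-3/2$. The Hessian inequality constrains all four-point connection probabilities of a forest with three roots, and we have used only one family of test vectors. Optimizing over them may give a numerical bound closer to $1.624$.

Second, Theorem~\ref{thm:transitive} concerns the mean distance. We do not know whether the distance is at least of order $\sqrt n$ with high probability on every transitive graph, or whether the complete graph minimizes $\ell$.

Third, summing \eqref{eq:tripod} over $v\ne z$ bounds the probability that two tree paths merge before $z$ by the expected number of earlier intersections of two independent loop-erased walks. It would be interesting to replace this expectation by a constant times the probability of such an intersection. This would extend the theorem of \cite{LPS} from one loop erasure to two.

\appendix
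\section{Proofs of the auxiliary lemmas}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:stable}]
(a) A nonzero nonnegative combination of points in the upper half-plane stays in it. By Hurwitz's theorem, limits of stable polynomials are stable, which covers real specializations. For the last operation, let $p\ne0$ be stable and fix the variables other than $s$ in the upper half-plane. The resulting polynomial $p(s)$ is nonzero, and its roots lie in the closed lower half-plane. If it is nonconstant, then $\operatorname{Im}(p'/p)<0$ on the upper half-plane, so $\zeta p+p'\ne0$ there. If it is constant, the same conclusion holds for $\zeta\ne0$. The case $\zeta=0$ follows by taking a limit.

(b) By the matrix-tree theorem, the polynomial is the determinant of the reduced Laplacian with edge weights $x$. If all weights lie in the upper half-plane, this symmetric matrix has positive definite imaginary part and is nonsingular.

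(c) If $a_0a_3>a_1a_2$, the map $t\mapsto-(a_0+a_2t)/(a_1+a_3t)$ preserves the upper half-plane. Its graph consists of zeros of the polynomial, contradicting stability.

(d) The homogenization of a stable polynomial with nonnegative coefficients is stable \cite[Thm.~4.5]{BBL}. It is then hyperbolic with a cone containing the positive orthant, and hence log-concave there \cite{Garding}. Thus $\log p$ is concave on the positive orthant. By continuity, its Hessian at zero, $\nabla^2p(0)-\nabla p(0)\nabla p(0)^{\top}$, is negative semidefinite.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:exit}]
Let $Y$ be a walk from $0$ independent of $\gamma_0$. Let $T^+$ be the first positive time at which $Y$ is on $\gamma_0$, and let $\sigma_L$ be its exit time from $\Lambda_L$.

Run Wilson's algorithm rooted at infinity \cite{BLPS}, first from $0$ and then from $x$. The path from $x$ to infinity contains $0$ exactly when the walk from $x$ first hits $\gamma_0$ at $0$. Reversing this walk gives
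\[
\tau(-x)=\E\,\#\{0\le t<T^+:Y_t=x\}.
\]
From any starting point, a walk spends expected time at most $CL^2$ in $\Lambda_L$. Summing over $x\in\Lambda_L$, we obtain
\begin{equation}\label{eq:Nsplit}
N(L)\le\E[T^+\wedge\sigma_L]+Cu(L),\qquad u(L):=L^2\,\pr(T^+>\sigma_L).
\end{equation}

By the same reversal, $\E[T^+\wedge\sigma_L]$ is the sum over $x\in\Lambda_L$ of the probability that the walk from $x$ first hits $\gamma_0$ at $0$ without leaving $\Lambda_L$. On this event, the path from $x$ reaches $0$ before leaving $\Lambda(x,2L)$. Translation invariance gives
\begin{equation}\label{eq:stopped}
\E[T^+\wedge\sigma_L]\le\E\xi_{2L}.
\end{equation}

By Doob's inequality, the conditional probability of $\sigma_{2L}-\sigma_L<L^2/8$, given $\gamma_0$ and $Y[0,\sigma_L]$, is at most $1/8$. Therefore
\[
\pr(T^+>\sigma_{2L})\le\pr\big(T^+\wedge\sigma_{2L}\ge L^2/8\big)+\tfrac18\,\pr(T^+>\sigma_L).
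\]
Markov's inequality and \eqref{eq:stopped} turn this into $u(2L)\le32\,\E\xi_{4L}+u(L)/2$. Since $u(1)\le1$, induction gives $u(L)\le64\,\E\xi_{2L}$ for every power of two $L$. The lemma follows from \eqref{eq:Nsplit} and \eqref{eq:stopped}.
\end{proof}

\end{document}
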